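# Simple modules in the blocks of Cherednik algebras and Hecke algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the characters of all simple modules in category $\mathcal O$ of the rational Cherednik algebra of an arbitrary complex reflection group, for all parameters. They are given by a recursion of Kazhdan–Lusztig type which uses only the character table of the group and its reflection representation. This yields the dimensions of the simple modules and the decomposition matrices of all Hecke algebras of complex reflection groups in characteristic zero. We also show that these matrices change only where the block structure changes, and that category $\mathcal O$ is Koszul for real parameters.

## 1. Introduction

Two questions arise for every flat family of algebras: what are the blocks of a fiber, and what are the simple modules in each block? Thiel [Th] showed that the first is governed by a stratification of the base. Towards the second, he proved an inclusion $\mathsf{DecGen}\subseteq\mathsf{BlGen}$, which says that the blocks are generic wherever the simple modules are, and he asked when equality holds. We answer the second question for one of the main examples of [Th], the Hecke algebras of complex reflection groups in characteristic zero, and for their highest weight covers.

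### 1.1. The setting

Let $W\subset\mathrm{GL}(\mathfrak h)$ be a finite complex reflection group and $r=\dim\mathfrak h$. For a reflecting hyperplane $H$, let $W_H$ be its pointwise stabilizer, of order $e_H$. Let $\alpha_H\in\mathfrak h^*$ have kernel $H$, and let $\alpha_H^\vee$ span the $W_H$-stable complement of $H$, with $\langle\alpha_H,\alpha_H^\vee\rangle=1$. Put $\varepsilon_{H,\nu}=e_H^{-1}\sum_{w\in W_H}\det(w)^\nu w$ for $\nu\in\mathbb Z/e_H$.

A *parameter* is a $W$-invariant family $k=(k_{H,\nu})$. The rational Cherednik algebra $\mathbf H$ is generated by $\mathbb C[\mathfrak h]\rtimes W$ and $\mathbb C[\mathfrak h^*]\rtimes W$, subject to
$$[y,x]=t\langle x,y\rangle+\sum_{H,\nu}e_H\langle\alpha_H,y\rangle\langle x,\alpha_H^\vee\rangle(k_{H,\nu+1}-k_{H,\nu})\varepsilon_{H,\nu}$$
for $x\in\mathfrak h^*$ and $y\in\mathfrak h$. In the introduction $t=1$. The central element $c=\sum e_Hk_{H,\nu}\varepsilon_{H,\nu}$ of $\mathbb CW$ acts on $\psi\in\mathrm{Irr}\,W$ by a scalar $c_\psi$, which is a real linear form in $k$.

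Category $\mathcal O$ is a highest weight category with standard, costandard and simple objects $\Delta(\chi)$, $\nabla(\chi)$, $L(\chi)$ for $\chi\in\mathrm{Irr}\,W$ [GGOR]. We grade these modules so that $\chi$ sits in degree $0$.

### 1.2. The character formula

Let $k$ be real and fix $\chi$. Let $\mathrm R(W)$ be the representation ring and $\lambda(u)=\sum_m(-u)^m[\Lambda^m\mathfrak h^*]$. We look for a series
$$\ell=\sum_{n\ge0}\ell_nu^n,\qquad \ell_n\in\mathrm R(W)[v^{\pm1}],\qquad \ell_0=\chi .$$
For $n>0$ and $\psi\in\mathrm{Irr}\,W$, let $b,b'\in\mathbb Z[v^{\pm1}]$ be the coefficients of $u^n\psi$ in $\ell\cdot\lambda(uv)$ and in $\ell\cdot\lambda(uv^{-1})$. We require:

- **(R1)** If $n>c_\chi-c_\psi$, then $b=0$.
- **(R2)** If $n<c_\chi-c_\psi$, then $b'=0$.
- **(R3)** If $n=c_\chi-c_\psi$, then $b=v^e\pi_{\chi\psi}(v)$ and $b'=v^e\pi_{\chi\psi}(v^{-1})$ for some $e\in\mathbb Z$ and some $\pi_{\chi\psi}\in v\mathbb Z[v]$.

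Put $\pi_{\chi\chi}=1$, and $\pi_{\chi\psi}=0$ in all remaining cases.

These rules determine $\ell$ recursively, because $b-b'$ involves only $\ell_0,\dots,\ell_{n-1}$. In (R3), either $b-b'=0$ and $\pi_{\chi\psi}=0$, or $e$ is the midpoint of the exponents of $b-b'$ and $b$ is the part above $e$. All the $\pi_{\chi\psi}$ are found after finitely many steps.

**Theorem 1.1.** *Let $k$ be real. The recursion has a solution, and the following holds.*

(a) *The graded character of $L(\chi)$ is $\ell|_{v=1}$, and $[L(\chi)]=\sum_\psi\pi_{\chi\psi}(1)[\Delta(\psi)]$.*

(b) *$\pi_{\chi\psi}(v)=\sum_m(-v)^m\dim\mathrm{Ext}^m_{\mathcal O}(L(\chi),\nabla(\psi))$.*

(c) *The $(\chi,\psi)$ entry of the inverse of the matrix $(\pi_{\chi\psi})$ is $\sum_m[\mathrm{rad}^m\Delta(\chi)/\mathrm{rad}^{m+1}\Delta(\chi):L(\psi)]\,v^m$.*

(d) *Category $\mathcal O$ is standard Koszul, and hence Koszul.*

In particular, one can read off which $L(\chi)$ are finite-dimensional.

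### 1.3. Blocks and decomposition matrices

**Theorem 1.2.** *Let $k,k'$ be complex parameters. Suppose that $c_\chi-c_\psi$ has the same value at $k$ and $k'$ whenever $\psi$ lies in the block of $\chi$ for $k$ or for $k'$. Then $L_k(\chi)$ and $L_{k'}(\chi)$ have the same graded character.*

Within a block the differences $c_\chi-c_\psi$ are integers. So the theorem applies to any $k$ and $k'=\mathrm{Re}\,k+\theta\,\mathrm{Im}\,k$, for all but countably many real $\theta$. Thus Theorem 1.1(a) covers all complex parameters.

Let $\mathcal H_k$ be the Hecke algebra of $W$ attached to $k$ in [GGOR]. Every complex specialization of the generic Hecke algebra is of this form.

**Corollary 1.3.**

(a) *The simple $\mathcal H_k$-modules are indexed by the $\chi$ with $\sum_\psi\pi_{\chi\psi}(1)\psi(1)\neq0$, and this number is their dimension. The decomposition matrix of $\mathcal H_k$ consists of the corresponding columns of $(\pi_{\chi\psi}(1))^{-1}$.*

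(b) *Let $Z$ be an irreducible subvariety of the parameter space of the Hecke algebra. If the fiber at a point of $Z$ has as many blocks as the fiber at a very general point of $Z$, then the two fibers have the same decomposition matrix, up to labelling.*

Part (b) answers the question of [Th] for these families, at closed points.

### 1.4. An example

Let $W=S_4$, $k_{H,0}=0$ and $k_{H,1}=-\frac12$. Take $\chi=(4)$. For $\psi=(31),(22),(211),(1^4)$ the values of $c_\chi-c_\psi$ are $2,3,4,6$.

Rule (R2) gives $\ell_1=v^{-1}(31)$. For $n=2$ and $\psi=(31)$ we find $b-b'=v^{-2}-1$, so $\pi_{\chi\psi}=-v$. Then $\ell_2=(4)+v^{-2}(22)$. For $n=3$ and $\psi=(22)$ we find $b-b'=v-v^{-3}$, so $\pi_{\chi\psi}=v^2$. The last two polynomials vanish. Hence
$$[L(4)]=[\Delta(4)]-[\Delta(31)]+[\Delta(22)].$$
For $\chi=(31)$, the polynomials at $(22),(211),(1^4)$ are $-v,\,0,\,-v$. Both rows agree with the canonical basis of [LT].

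### 1.5. The method

In §3 we decompose every simple module into subspaces on which the contravariant form is definite. The series $\ell$ records this decomposition, and (R1) and (R2) follow from Kähler identities for two Koszul complexes. In §4 we put mixed Hodge structures on the projective modules.

Rule (R3) says that these structures are of Tate type, and this is the main point. We prove it by computing the effect of homological duality in two ways. On the generic fiber over $\mathfrak h$, duality preserves the Hodge filtration (§5). On Hom spaces, it exchanges the Hodge filtration with the conjugate filtration (§6).

### 1.6. An open problem

The proof uses positivity over $\mathbb R$ and needs $t\neq0$. It says nothing about positive characteristic or about restricted rational Cherednik algebras. For the latter, the question of [Th] is not settled here.

### 1.7. Remark

The multiplicities in $\mathcal O$ were known for symmetric groups [Ro] and for $G(\ell,1,n)$, where Koszulity was also known [RSVV, Lo, We]. They were known for some small groups, such as the dihedral groups [Ch] and $H_3$ [BP]. For Weyl groups there is a geometric approach through double affine Hecke algebras [Va]. For Hecke algebras see [Ar, GJ, CM]. To our knowledge, no formula valid for all $W$ was available.

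Lemma 2.1 goes back to Dunkl and Opdam [DO]. For unitary modules it leads to a Hodge decomposition [HW]. The link between Hodge filtrations and indefinite forms comes from real reductive groups [SV, ALTV, DV]. The inductive proof of positivity is in the spirit of [EW], and the use of weights follows [De, BGS]. The lattices of §5 are analogues of the stable bases studied for $S_n$ in [GN].

## 2. Koszul complexes

> Throughout this section, $t$ and $k$ take values in a regular commutative $\mathbb C$-algebra $R$. Modules are graded by $\deg x=1$ and $\deg y=-1$. They vanish in very negative degrees, and their components are finitely generated projective over $R$. Hom and Ext are taken in the category of all graded modules.

Fix a $W$-invariant inner product on $\mathfrak h^*$, an orthonormal basis $(x_a)$, and its dual basis $(y_a)$. The Euler element $\mathrm{eu}=\sum x_ay_a-c$ satisfies $[\mathrm{eu},x]=tx$ and $[\mathrm{eu},y]=-ty$.

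A *label* is a pair $j=(\psi,n)\in\mathrm{Irr}\,W\times\mathbb Z$, and $n$ is its degree. For a module $M$ put
$$K_m(M)_j=\mathrm{Hom}_W(\psi,\Lambda^m\mathfrak h^*\otimes M_{n-m}),\qquad d=\sum\iota(y_a)\otimes x_a,\qquad \partial=\sum(x_a\wedge)\otimes y_a .$$
This gives two complexes. The complex $K^d(M)_j$ has $K_m$ in cohomological degree $-m$, and $K^\partial(M)_j$ has $K_m$ in degree $m$. Let $\Delta(j)$ and $\nabla(j)$ be the standard and costandard modules with $\psi$ in degree $n$. Then
$$\mathrm{RHom}(\Delta(j),M)=K^\partial(M)_j,\qquad \mathrm{RHom}(M,\nabla(j))=K^d(M)_j^*.$$

**Lemma 2.1.** *On $K_m(M)_j$ we have $d\partial+\partial d=\mathrm{eu}+mt+c_\psi$, where $\mathrm{eu}$ acts on the factor $M$.*

*Proof.* The left side is $\sum x_ay_a+\sum(x_b\wedge)\iota(y_a)\otimes[y_b,x_a]$. The term $t\langle x,y\rangle$ of the commutator contributes $mt$. Put $\rho_H=(\alpha_H\wedge)\iota(\alpha_H^\vee)$. The idempotent $\varepsilon_{H,\nu}$ acts diagonally as $(1-\rho_H)\otimes\varepsilon_{H,\nu}+\rho_H\otimes\varepsilon_{H,\nu-1}$. So the other terms of the commutator add up to the diagonal action of $c$ minus its action on $M$. ∎

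**Lemma 2.2.** *Every module $M$ has a functorial resolution with an exhaustive increasing filtration whose layers are $\bigoplus_{\deg j=n}\Delta(j)\otimes_RK^d(M)_j$.*

*Proof.* Let $B=R[\mathfrak h^*]\rtimes W$. Give $\mathbf H\otimes_B(\Lambda^\bullet\mathfrak h^*\otimes M)$ the differential
$$h\otimes\xi\otimes w\mapsto\sum_a\big(hx_a\otimes\iota(y_a)\xi\otimes w-h\otimes\iota(y_a)\xi\otimes x_aw\big).$$
This is well defined because $W_H$ fixes the image of $\iota(\alpha_H^\vee)$. By the PBW theorem it is the Koszul resolution of $M$ over $R[\mathfrak h]$. Filter it by the degree of $\Lambda^\bullet\mathfrak h^*\otimes M$. ∎

It follows that $\mathrm{RHom}(M,N)$ is filtered with layers
$$K^d(M)_j^*\otimes_RK^\partial(N)_j. \tag{2.1}$$
We use this only when all but finitely many layers are acyclic.

**Lemma 2.3.** *Let $M$ and $M'$ vanish in negative degrees, with $M_0=M_0'=R\otimes\chi$, and let $\mathrm{eu}$ act on both by $nt-c_\chi$ in degree $n$. Suppose that for each label of positive degree, either both complexes $K^d$ or both complexes $K^\partial$ are acyclic. Then the identity in degree $0$ extends to an isomorphism $M\simeq M'$.*

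*Proof.* We use induction on the degree. The space $K_0$ is either the cokernel of $d:K_2\to K_1$ or the kernel of $\partial:K_1\to K_2$. In each case Lemma 2.1 determines the remaining map between $K_0$ and $K_1$. ∎

### 2.1. Homological duality

The assignment $x\mapsto x$, $y\mapsto-y$, $w\mapsto w^{-1}$ identifies $\mathbf H^{\mathrm{op}}$ with the Cherednik algebra $\mathbf H^\dagger$ with parameter $k^\dagger_{H,\nu}=-k_{H,1-\nu}$. Put $\psi^\dagger=\psi^*\otimes\Lambda^r\mathfrak h^*$ and $(\psi,n)^\dagger=(\psi^\dagger,r-n)$. Then $c^\dagger_{\psi^\dagger}=-c_\psi$.

Let $\mathbb DM=\mathrm{RHom}_{\mathbf H}(M,\mathbf H)[r]$, using maps of all degrees; compare [GGOR, §4]. The Koszul resolution gives $\mathbb D\Delta(j)=\Delta^\dagger(j^\dagger)$. The resolution of Lemma 2.2 with $x$ and $y$ exchanged gives a natural isomorphism
$$\mathbb DM\simeq\mathrm{RHom}_{R[\mathfrak h]}(M,R[\mathfrak h])\otimes\Lambda^r\mathfrak h^* \tag{2.2}$$
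for $M$ finitely generated. In particular, $\Delta(j)$ and $\Delta^\dagger(j^\dagger)$ are in perfect duality over $R[\mathfrak h]$.

For an $\mathbf H^\dagger$-module $N$, let $\langle N,M\rangle$ be the degree zero part of $N\otimes^L_{\mathbf H}M[-r]$. We have $\langle\Delta^\dagger(j^\dagger),M\rangle=K^\partial(M)_j$ and $\langle N,\Delta(j)\rangle=K^\partial(N)_{j^\dagger}$. Applying Lemma 2.2 to either argument gives two filtrations of $\langle N,M\rangle$, with layers
$$K^d(N)_{j^\dagger}\otimes K^\partial(M)_j\qquad\text{and}\qquad K^\partial(N)_{j^\dagger}\otimes K^d(M)_j . \tag{2.3}$$

## 3. Hodge structures on simple modules

> In §§3, 4 and 6, we have $R=\mathbb C$ and $t=1$, the parameter $k$ is real, and $\kappa\in\mathbb R$ is fixed.

From now on, $\mathcal O$ denotes the category of finitely generated modules on which $\mathrm{eu}-n-\kappa$ is nilpotent in degree $n$. This is a sum of blocks of the category of §1, and every block occurs for some $\kappa$. Put
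$$E(j)=n+\kappa+c_\psi,\qquad I=\{j\mid E(j)=0\}.$$
The simple objects are the $L(i)$ with $i\in I$, and $P(i)$ denotes the projective cover of $L(i)$. Since $\mathrm{Ext}^{>0}(\Delta,\nabla)=0$, the Ext groups of §2 agree with those of $\mathcal O$.

For $\mathbf H^\dagger$ we take $\kappa^\dagger=-\kappa-r$ and obtain a category $\mathcal O^\dagger$. Then $E^\dagger(j^\dagger)=-E(j)$.

A simple module has *full support* if it is not torsion over $\mathbb C[\mathfrak h]$. We use two results from [GGOR, Proposition 5.21 and Theorem 5.16]. Their hypothesis $\dim\mathcal H_k=|W|$ holds by [Et].

- **(G1)** The injective hull of a simple module of full support is projective.
- **(G2)** Let $P^\circ$ be the sum of the projective covers of the simple modules of full support. Then the functor $\mathrm{Hom}(P^\circ,-)$ to $\mathrm{End}(P^\circ)$-modules is fully faithful on projectives.

Let $L=L(i)$. As $k$ is real, $L$ carries a nondegenerate $W$-invariant Hermitian form $S$ for which $x_a$ is adjoint to $y_a$. We normalize $S$ to be positive in the lowest degree.

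**Proposition 3.1.** *There is an $S$-orthogonal decomposition $L=\bigoplus_pL^p$ into graded $W$-submodules with the following properties. The lowest degree lies in $L^0$, the form $(-1)^pS$ is positive definite on $L^p$, and*
$$xL^p\subset L^p\oplus L^{p+1},\qquad yL^p\subset L^p\oplus L^{p-1}.$$

*Proof.* The condition on $y$ follows from the one on $x$ by adjunction. Suppose the decomposition is constructed in degrees less than $n$, where $n>\deg i$. Fix $j=(\psi,n)$, and write $K_m=K_m(L)_j$ and $E=E(j)$. We have to decompose $K_0$.

The form $S$ induces forms on the $K_m$, for which $\partial$ is adjoint to $d$. For $m\ge1$ the space $K_m$ is already graded by $p$. Between these spaces we have $d=d_0+d_1$, where $d_a$ raises $p$ by $a$. Let $*$ denote the adjoint for the positive form $\bigoplus(-1)^pS$. Then $\partial=d_0^*-d_1^*$.

Put $\Box_a=d_ad_a^*+d_a^*d_a$. Separating degrees in $d^2=0$ and in Lemma 2.1 gives
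$$d_0^2=d_1^2=d_0d_1+d_1d_0=0,\qquad d_0d_1^*+d_1^*d_0=0,\qquad \Box_0-\Box_1=E \tag{3.1}$$
wherever these expressions avoid $K_0$.

Let $T_m=\ker d_0^*\cap\ker d_1^*\subset K_m$. Then $K_m=T_m\oplus(d_0K_{m+1}+d_1K_{m+1})$ for $m\geq1$. Hence
$$K_1=T_1+d_0T_2+d_1T_2+d_0d_1K_3 .$$
The last summand lies in $dK_2$. Moreover $dd_1w=-dd_0w$ for $w\in K_2$. Since $K_0=dK_1$, we get $K_0=dT_1+dd_0T_2$. For $w,w'\in K_1$, Lemma 2.1 gives
$$S(dw,dw')=E\,S(w,w')-S(\partial w,\partial w'). \tag{3.2}$$
So $dT_1$ is orthogonal to $dd_0T_2$, and $S(dw,dw')=E\,S(w,w')$ on $T_1$.

By (3.1), $d_1^*d_1$ preserves $T_2$. Choose a homogeneous orthonormal basis of $T_2$ consisting of eigenvectors. If $w$ is a basis vector of degree $p$, then $d_1^*d_1w=\mu w$ and $d_0^*d_0w=(\mu+E)w$, where $\mu\ge0$ and $\mu+E\ge0$. Again by (3.1), $d_0T_2$ is orthogonal to $d_1T_2$, and
$$\partial d_0w=(\mu+E)w,\qquad\partial d_1w=-\mu w.$$
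Apply (3.2) to $d_0w$ and $d_1w'$. It shows that the vectors $dd_0w$ are mutually orthogonal, and that
$$S(dd_0w,dd_0w)=(-1)^{p+1}\mu(\mu+E).$$

We now have an orthogonal spanning family of $K_0$. As $S$ is nondegenerate, its isotropic members vanish and the others form a basis. Put $dd_0w$ in degree $p+1$. Put $dT_1^p$ in degree $p$ if $E>0$, and in degree $p+1$ if $E<0$. If $E=0$, then $dT_1=0$. The signs are as required, and $dK_1^p\subset K_0^p\oplus K_0^{p+1}$. ∎

### 3.1. Rees modules

Put $F^pL=\bigoplus_{p'\ge p}L^{p'}$ and $\bar F^qL=\bigoplus_{p\le-q}L^p$.

More generally, two decreasing filtrations $F,\bar F$ of a module $M$ by graded $W$-submodules are *admissible* if they are finite in each degree and
$$xF^p\subset F^p,\quad yF^p\subset F^{p-1},\qquad x\bar F^q\subset\bar F^{q-1},\quad y\bar F^q\subset\bar F^q .$$
The Rees modules $M_F=\bigoplus F^pz^{-p}$ and $M_{\bar F}=\bigoplus\bar F^qz^{-q}$ are then modules over the Cherednik algebra with $R=\mathbb C[z]$ and parameters $(z,zk)$. Here $y$ acts on $M_F$ as $zy$, and $x$ acts on $M_{\bar F}$ as $zx$. Each carries a second grading, the *Hodge grading*, in which $z$ has degree $-1$.

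A *Rees pair* consists of two finitely generated graded $\mathbb C[z]$-modules and an identification of their fibers at $z=1$. Rees pairs form an abelian category. The torsion-free ones are the finite-dimensional vector spaces with two filtrations. Such a pair is *pure of weight $w$* if it is the direct sum of the spaces $F^p\cap\bar F^q$ with $p+q=w$, whose elements have *type* $(p,q)$.

The Koszul complexes of $M_F$ and $M_{\bar F}$ form complexes of Rees pairs. The factor $\mathfrak h^*$ has type $(0,-1)$ in $K^d$ and type $(1,0)$ in $K^\partial$.

The identities (3.1) now hold on all of $K(L)_j$. For $j\in I$, let $\mathrm{Harm}_m(L)_j$ be the kernel of $\Box_0=\Box_1$ on $K_m$. It is killed by $d$ and by $\partial$.

**Corollary 3.2.**

(a) *If $E(j)>0$, then $K^d(L_F)_j$ and $K^\partial(L_{\bar F})_j$ are acyclic. If $E(j)<0$, then $K^\partial(L_F)_j$ and $K^d(L_{\bar F})_j$ are acyclic.*

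(b) *If $j\in I$, then $\mathrm{Harm}_m(L)_j$ represents the cohomology of all four complexes at $K_m$. Its part of degree $p$ has type $(p,-p-m)$ in $K^d$ and type $(p+m,-p)$ in $K^\partial$. So the cohomology pairs are pure, of weight equal to the cohomological degree.*

*Proof.* On $L_F$ the differentials are $d_0+zd_1$ and $zd_0^*-d_1^*$. The operators $d_0^*$ and $-d_1$ are null homotopies for $\Box_0$ and $\Box_1$, respectively. On $L_{\bar F}$ the differentials are $zd_0+d_1$ and $d_0^*-zd_1^*$. The operators $d_1^*$ and $d_0$ are null homotopies for $\Box_1$ and $\Box_0$, respectively. Finally, $\Box_0$ and $\Box_1$ are nonnegative, they commute with $d_0$, $d_1$ and their adjoints, and $\Box_0-\Box_1=E(j)$. ∎

## 4. Mixed modules

For a Rees pair $U$, write $U\le w$ if $U$ is torsion-free and $F^p\cap\bar F^q=0$ whenever $p+q>w$. This property passes to subobjects and to extensions.

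**Lemma 4.1.** *Let $f:U'\to U$ be a morphism, with $U'$ pure of weight $w$ and $U\le w$. Then $\ker f$ is pure of weight $w$, and $\mathrm{coker}\,f\le w$. If $U$ is pure of weight $w$, then so is $\mathrm{coker}\,f$. If $U\le w-1$, then $f=0$.*

*Proof.* Choose a bigrading of $U$ which splits both filtrations. For $p+q=w$ we have $F^pU\cap\bar F^qU=U^{p,q}$. So $f$ is bigraded. ∎

A *mixed module* is a module $M\in\mathcal O$ with admissible filtrations $F,\bar F$ and a finite increasing filtration $\mathsf W$ by submodules, subject to one condition. With its induced filtrations, $\mathrm{gr}^{\mathsf W}_wM$ must be a sum of modules $L(i)\otimes U$ with $U$ pure of weight $w$. The types occurring in these $U$ are the *types of $L(i)$ in $M$*.

Each component of a mixed module is a complex mixed Hodge structure. By [De, 1.2.10], mixed modules therefore form an abelian category, in which all morphisms are strict.

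Let $M^\vee$ be the graded antilinear dual of $M$, with $x_a$ adjoint to $y_a$. We give it the filtrations $F^p=(\bar F^{1-p})^\perp$ and $\bar F^q=(F^{1-q})^\perp$, and the dual weight filtration. Then $L^\vee=L$. So $M^\vee$ is mixed, and a type $(p,q)$ in $M$ becomes $(-q,-p)$ in $M^\vee$.

**Lemma 4.2.** *Corollary 3.2(a) holds for every mixed module $M$. For $j\in I$, the cohomology pairs of $K^d(M)_j$ and $K^\partial(M)_j$ are torsion-free.*

*Proof.* The first claim passes to extensions. For the second, use the spectral sequence of $\mathsf W$. By Corollary 3.2(b), its first page is pure, the first differential preserves weights, and the later ones lower them. By Lemma 4.1, the second page is pure and the sequence degenerates there. ∎

For mixed modules $M,N$, consider $\mathrm{RHom}(M_F,N_F)$ and $\mathrm{RHom}(M_{\bar F},N_{\bar F})$, using maps of all Hodge degrees. In both, the layers (2.1) with $j\notin I$ are acyclic. So their cohomology groups form Rees pairs with fibers $\mathrm{Ext}^m(M,N)$, and we denote these pairs by the same symbol.

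**Lemma 4.3.** *If $\deg i>\deg i'$, then $\mathrm{Ext}^1(L(i),L(i'))\to\mathrm{Ext}^1(\Delta(i),L(i'))$ is surjective.*

*Proof.* Write $L=L(i)$ and $L'=L(i')$. Take a non-split extension of $\Delta(i)$ by $L'$. The endomorphism given by $\mathrm{eu}-n-\kappa$ in degree $n$ factors through a map $\Delta(i)\to L'$, so it vanishes. Divide by a submodule which is maximal among those meeting $L'$ trivially. We obtain a module $X$ with socle $L'$, such that $X''=X/L'$ is a nonzero quotient of $\Delta(i)$. It suffices to show that $X''=L$.

Suppose not. Let $j$ be a label of least degree occurring in $\mathrm{rad}\,X''$, and let $0\neq\bar w\in K_0(\mathrm{rad}\,X'')_j$. Then $j\in I$, and $K_m(X'')_j=K_m(L)_j$ for $m\geq1$. We can write $\bar w=d\bar g$, where $\bar g\in K_1(L)_j$ is a $d$-cycle for $L$. After changing $\bar g$ by a boundary, we may assume that it is harmonic.

Lift $\bar g$ to $g\in K_1(X)_j$. Then $\partial g$ is a $\partial$-cycle in $K_2(L')_j$. After changing $g$ by an element of $K_1(L')_j$, we may assume that $\partial g$ is harmonic. Lemma 2.1 now gives $\partial dg=-d\partial g=0$.

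So the image of $dg\ne0$ is killed by $\mathfrak h$, and it generates a submodule living in degrees at least $\deg j>\deg i'$. This submodule does not contain the socle $L'$, a contradiction. ∎

**Lemma 4.4.** *For simple modules $L,L'$, the pair $\mathrm{Ext}^1(L,L')$ is pure of weight $1$, and $\mathrm{Ext}^2(L,L')\le2$.*

*Proof.* Write $L=L(i)$ and $L'=L(i')$. The filtration (2.1) gives a spectral sequence of Rees pairs. By Corollary 3.2, its first page is pure of weight $m$ in total degree $m$.

In total degree $0$ this page is $\mathrm{Hom}(L,L')$. In total degree $1$ it is $\mathrm{Harm}_1(L)_{i'}^*\oplus\mathrm{Harm}_1(L')_i$, and at most one of the summands is nonzero. By Lemma 4.3 and the duality $\vee$, its dimension is at most $\dim\mathrm{Ext}^1(L,L')$.

So all differentials leaving total degrees $0$ and $1$ vanish at $z=1$. By induction on the page, their targets are subobjects of the first page, and hence torsion-free. Therefore these differentials vanish, and both claims follow. ∎

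**Proposition 4.5.** *The module $P=P(i)$ has a mixed structure with $\mathsf W_{-a}P=\mathrm{rad}^aP$. For every simple $L$, the Rees pair $\mathrm{Ext}^1(P,L)$ is zero.*

*Proof.* Put $M_a=P/\mathrm{rad}^{a+1}P$. We construct the mixed structure on $M_a$ by induction, and show along the way that for all simple $L$,
$$\mathrm{Ext}^1(M_a,L)\text{ is pure of weight }a+1,\qquad\mathrm{Ext}^2(M_a,L)\le a+2 .$$
The case $a=0$ is Lemma 4.4.

The module $M_a$ is the universal extension of $M_{a-1}$ by $Y=\bigoplus_LL\otimes\mathrm{Ext}^1(M_{a-1},L)^*$, which is pure of weight $-a$. The extension class lies in $F^0$ and in $\bar F^0$. So it lifts to extensions of both Rees modules. These define filtrations which make $M_a$ mixed.

By construction, $\mathrm{Hom}(Y,L)\to\mathrm{Ext}^1(M_{a-1},L)$ is an isomorphism of Rees pairs. We get an exact sequence
$$0\to\mathrm{Ext}^1(M_a,L)\to\mathrm{Ext}^1(Y,L)\to\mathrm{Ext}^2(M_{a-1},L)\to\mathrm{Ext}^2(M_a,L)\to\mathrm{Ext}^2(Y,L).$$
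Lemma 4.4 and Lemma 4.1, applied to the map out of $\mathrm{Ext}^1(Y,L)$, complete the induction. For large $a$ we have $M_a=P$. Then $\mathrm{Ext}^1(P,L)$ is torsion-free with zero fiber, so it vanishes. ∎

We record three consequences.

First, $\mathrm{Hom}(P(i),-)$ is an exact functor from mixed modules to mixed Hodge structures, also on the level of Rees modules. Here $\mathsf W_w\mathrm{Hom}(P(i),M)=\mathrm{Hom}(P(i),\mathsf W_wM)$, and the types of this space are the types of $L(i)$ in $M$. Since $\mathrm{rad}^a\mathsf W_wM\subset\mathsf W_{w-a}M$, composition and evaluation are morphisms.

Second, $\Delta(i)$ is the cokernel of the evaluation map from the $P(j)$ with $\deg j<\deg i$. So it is mixed, and its weight filtration is the radical filtration.

Third, $\nabla(i)=\Delta(i)^\vee$ and the injective module $Q=P(i)^\vee$ are mixed. The functor $\mathrm{Hom}(-,Q)$ is exact on Rees modules, and it turns a type $(p,q)$ of $L(i)$ into $(-p,-q)$.

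**Lemma 4.6.** *Let $M$ be mixed, and take any composition series of the underlying module. On each factor, the filtration induced by $F$ is a shift of the filtration of §3.1.*

*Proof.* Let $M''/M'\simeq L$ be a factor, and let $P$ be its projective cover. The filtration induced on the line $\mathrm{Hom}(P,M'')/\mathrm{Hom}(P,M')$ jumps at some index $p$. A representative $P\to M''$ in $F^p$ shows that $F^{a+p}(M''/M')\supset F^aL$ for all $a$.

As the factors isomorphic to $L$ vary, the indices $p$ run through the first entries of the types of $L$ in $M$. So in each degree, the dimensions of either side sum over all factors to the dimension of the same step of $F$ on $M$. Hence all the inclusions are equalities. ∎

## 5. Standard modules in families

> In this section, $R$ is the polynomial ring in $t$ and the $k_{H,\nu}$ unless stated otherwise. The variables of $R$ and the $y_a$ have Hodge degree $-1$, and the $x_a$ have Hodge degree $0$. We fix $\chi$, placed in degree $0$.

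For a label $j=(\psi,n)$ with $n>0$, put $E_j=nt+c_\psi-c_\chi$. The real hyperplanes $E_j=0$ form a locally finite arrangement in the half-space $t>0$. *Restriction to the line through* a real point $(1,k)$ means the base change to $\mathbb C[z]$ with parameters $(z,zk)$.

**Proposition 5.1.** *For each chamber $C$ there is a Hodge graded $\mathbf H$-module $X_C$ with*
$$\Delta(\chi)\subset X_C\subset\Delta(\chi)\otimes\mathrm{Frac}\,R$$
*and the following properties. Its components are free over $R$, and its degree zero part is $R\otimes\chi$. The complex $K^d(X_C)_j$ is split exact if $E_j>0$ on $C$. The complex $K^\partial(X_C)_j$ is split exact if $E_j<0$ on $C$.*

*Proof.* We construct $X=X_C$ by induction on the degree. Put $K_0(X)_j=dK_1(X)_j$ if $E_j>0$ on $C$, and $K_0(X)_j=\partial^{-1}K_1(X)_j$ if $E_j<0$ on $C$. This defines a submodule, because $\partial d=E_j-d\partial$ on $K_1$.

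Choose a point $(1,k)\in C$, and let $L=L_k(\chi)$. Suppose that in degrees less than $\deg j$ the module $X$ is free and restricts to $L_F$ on the line through $(1,k)$. If $E_j>0$, then by Corollary 3.2(a) the fiber of $(K_{\ge1}(X)_j,d)$ at the origin is exact except at $K_1$. A bounded complex of graded free $R$-modules is the sum of a split exact complex and a minimal one. So this complex is split, with free cokernel at $K_1$. This cokernel is $K_0(X)_j$, since the Koszul complex is generically exact.

If $E_j<0$, the same argument applies to $\partial$ and its kernel. In both cases, the argument of Lemma 2.3 shows that $X$ restricts to $L_F$ in the new degree. ∎

For a real point $(1,k)$, let $X^\pm$ be the modules of the chambers containing $(1\pm\epsilon,k)$ for small $\epsilon>0$. The construction gives $X^+\subset X^-$.

**Lemma 5.2.** *On the line through $(1,k)$, the inclusion $X^+\subset X^-$ restricts to the canonical map $\Delta(\chi)_F\to\nabla(\chi)_F$.*

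*Proof.* Take $\kappa=-c_\chi$, and let $j\in I$ have positive degree. The complexes $K^d(\Delta(\chi)_F)_j$ and $K^\partial(\nabla(\chi)_F)_j$ are acyclic at $z=1$, and hence acyclic by Lemma 4.2. The same lemma handles the labels outside $I$. Now apply Lemma 2.3. The restricted map is the identity in degree $0$, which determines it. ∎

The next lemma is where the self-duality of the Hecke algebra enters, through (G1).

**Lemma 5.3.** *Take $R=\mathbb C[[h]]$, $t=1$ and the parameter $(s_0+h)k$, where $s_0\ne0$ and $k$ are real. Identify $\nabla(\chi)$ with $\Delta(\chi)$ over $\mathbb C((h))$, and likewise for $\mathbf H^\dagger$. Then the pairing (2.2) between $\nabla(\chi)$ and $\nabla^\dagger(\chi^\dagger)$, localized at the prime $(h)$ of $R[\mathfrak h]$, is a power of $h$ times a perfect pairing.*

*Proof.* The deformation over $R$ of the summand $\mathcal O$ containing $\Delta(\chi)$ is a highest weight category [GGOR, Ro]. It is semisimple over $\mathbb C((h))$, because labels of different degrees in $I$ have different values of $c_\psi$.

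Let $Q$ be the projective lift of the sum of the injective hulls of the simple modules of full support; see (G1). It has a $\nabla$-filtration, since its reduction does. The module $\mathbb DQ$ also has a $\nabla$-filtration, since
$$\mathrm{Ext}^1(\mathbb D\Delta(j),\mathbb DQ)=\mathrm{Ext}^1(Q,\Delta(j))=0.$$

Over $\mathbb C((h))$, write $Q=\bigoplus\Delta(j)\otimes U_j$ and $\mathbb DQ=\bigoplus\Delta^\dagger(j^\dagger)\otimes U_j^*$. Each $U_j$ is nonzero, because $\Delta(j)$ has a composition factor of full support.

The $\nabla$-filtration of $Q$ consists of the saturated submodules spanned by the summands with $\deg j\ge n$. Its layers are sums of modules $\nabla(j)\otimes\Lambda_j$, for lattices $\Lambda_j\subset U_j$. Similarly, the layers of $\mathbb DQ$ are sums of modules $\nabla^\dagger(j^\dagger)\otimes\Lambda'_j$.

By (2.2), $Q$ and $\mathbb DQ$ are in perfect duality. As $\dagger$ reverses degrees, the two filtrations annihilate each other. So after localization at $(h)$, the layers $\nabla(j)\otimes\Lambda_j$ and $\nabla^\dagger(j^\dagger)\otimes\Lambda_j'$ are in perfect duality. If a tensor product of two pairings over a discrete valuation ring is perfect, then each factor is perfect up to a scalar. ∎

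Put $\Phi M=\mathbb C(\mathfrak h)\otimes_{\mathbb C[\mathfrak h]}M$. This functor is exact. Since $x$ preserves $F$, the space $\Phi M$ inherits a filtration $F$.

**Proposition 5.4.** *Let $k$ be real. Under the pairing (2.2), the filtrations $F$ on $\Phi\Delta(\chi)$ and on $\Phi\Delta^\dagger(\chi^\dagger)$ are dual to each other, up to a shift.*

*Proof.* Restrict $X^+$ to the plane of parameters $(t,sk)$, and call the result $X$. Let $X^\dagger$ be the analogous module for $\mathbf H^\dagger$ and $\chi^\dagger$. Only finitely many $E_j$ are negative on the chamber, so these modules are finitely generated over $\mathbb C[t,s][\mathfrak h]$. They are also flat over $\mathbb C[t,s]$. Hence $\Phi X$ and $\Phi X^\dagger$ are graded free modules over $\mathbb C(\mathfrak h)[t,s]$. Generically they are dual to each other by (2.2).

We examine this pairing at the primes of height one. The forms $E_j$ which are negative on the chamber vanish on lines $s=s_0t$ with $0<s_0<1$. Every $E_j$ that vanishes on such a line is negative on the chamber.

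Away from these finitely many lines, Lemma 2.3 gives $X=\Delta(\chi)$ and $X^\dagger=\Delta^\dagger(\chi^\dagger)$, so the pairing is perfect. At the generic point of such a line, Lemma 2.3 gives $X=\nabla(\chi)$ and $X^\dagger=\nabla^\dagger(\chi^\dagger)$. By Lemma 5.3, the pairing there is perfect up to a power of $s-s_0t$.

After rescaling by a product of such powers, the pairing is homogeneous and perfect in codimension one, hence perfect. The rescaling factor is nonzero at $(1,1)$. Now restrict to the line $s=t$ and apply Lemma 5.2. ∎

## 6. The Tate property

For $N\in\mathcal O^\dagger$, put $N^\circ=H^0\mathbb DN\in\mathcal O$, and similarly in the other direction. By (2.2), the other cohomology modules of $\mathbb DN$ are torsion over $\mathbb C[\mathfrak h]$, and $\Phi N^\circ$ is dual to $\Phi N$. So $N\mapsto N^\circ$ induces a duality between the quotients of $\mathcal O^\dagger$ and $\mathcal O$ by the torsion modules.

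Fix a simple module $L\in\mathcal O$ of full support. Let $L^\dagger\in\mathcal O^\dagger$ be the simple module corresponding to $L$ under this duality, and let $Q$ be the injective hull of $L$. The functor $\mathrm{Hom}(-,Q)$ kills torsion modules, so
$$\langle N,Q\rangle=\mathrm{Hom}(N^\circ,Q). \tag{6.1}$$
For simple $N$, this space is a line if $N=L^\dagger$, and zero otherwise.

We now pair the filtration $F$ on $N$ with the filtration $\bar F$ on $Q$. To do so, add the degree $n$ to the Hodge degree of $Q_{\bar F}$. Then $x$ has Hodge degree $0$ and $y$ has Hodge degree $-1$, as on $N_F$.

**Lemma 6.1.**

(a) *For $N\in\mathcal O^\dagger$ simple, $\langle N_F,Q_{\bar F}\rangle$ is a graded free $\mathbb C[z]$-module, concentrated in cohomological degree $0$.*

(b) *For $i\in I$, the isomorphism (6.1) lifts to an isomorphism*
$$\langle\Delta^\dagger(i^\dagger)_F,Q_{\bar F}\rangle\simeq\mathrm{Hom}(\Delta(i)_{\bar F},Q_{\bar F}),$$
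*up to a shift of the Hodge grading.*

*Proof.* Since $E^\dagger(j^\dagger)=-E(j)$, Lemma 4.2 shows that in both filtrations (2.3) the layers with $j\notin I$ are acyclic.

By (G1), $Q$ is projective and injective. So for $j\in I$, the complexes $K^d(Q)_j$ and $K^\partial(Q)_j$ have cohomology only in degree $0$. By Lemma 4.2, the corresponding complexes of $Q_{\bar F}$ are quasi-isomorphic to free modules in degree $0$.

Reduce modulo $z$. The first filtration in (2.3) shows that the cohomology lies in degrees $\le0$. The second shows that it lies in degrees $\ge0$. This proves (a).

For (b), use the first filtration in (2.3) on the left and (2.1) on the right. By Lemma 4.2, only the layer $j=i$ survives on either side. So both sides are $K^\partial(Q_{\bar F})_i$. ∎

**Proposition 6.2.** *There are integers $\tau_i$ for $i\in I$, and $\sigma_L$ for $L$ of full support, such that every type $(p,q)$ of $L$ in $\Delta(i)$ satisfies $p-q=\tau_i-\sigma_L$.*

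*Proof.* Write $\Delta=\Delta(i)$ and $\Delta^\dagger=\Delta^\dagger(i^\dagger)$. Refine the weight filtration to a composition series $\Delta=M_0\supset M_1\supset\cdots$ by mixed submodules. Let $N_a\subset\Delta^\dagger$ be the annihilator of $M_a$ under the pairing (2.2).

Suppose that $M_{a-1}/M_a$ is $L$, with type $(p,q)$. Then $L^\dagger$ is the only composition factor of full support in $N_a/N_{a-1}$. Refine the chain of the $N_a$ to a composition series, and give all its terms the filtration induced by $F$. By Lemma 4.6, every factor carries a shift of its standard filtration. Let $p^\dagger$ be the shift on this factor $L^\dagger$. We compute $p^\dagger$ in two ways.

First apply $\Phi$. By Proposition 5.4, the filtered spaces $\Phi(M_{a-1}/M_a)$ and $\Phi(N_a/N_{a-1})$ are dual, up to a shift which depends only on $i$. They are $\Phi L$ shifted by $p$ and $\Phi L^\dagger$ shifted by $p^\dagger$. Comparing the largest index of the first with the smallest index of the second gives
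$$p+p^\dagger=f(i)+g(L)$$
for integers $f(i)$ and $g(L)$ depending only on the indicated data.

Next apply $\langle-,Q\rangle$. By Lemma 6.1(a), this functor is exact on the Rees modules of our series and takes them to free modules. So the filtration induced on the line $\langle N_a,Q\rangle/\langle N_{a-1},Q\rangle$ jumps at $p^\dagger$ plus a constant depending only on $L$.

By (6.1), the subspace $\langle N_a,Q\rangle$ of $\langle\Delta^\dagger,Q\rangle=\mathrm{Hom}(\Delta,Q)$ is $\mathrm{Hom}(\Delta/M_a,Q)$. So the line in question is $\mathrm{Hom}(M_{a-1}/M_a,Q)$. By Lemma 6.1(b), its filtration is a shift of $\bar F$, which jumps at $-q$. Hence
$$q+p^\dagger=f'(i)+g'(L).$$
Subtracting the two equations proves the claim. ∎

**Theorem 6.3.** *There are integers $\sigma_i$ for $i\in I$ such that every type $(p,q)$ of $L(j)$ in $P(i)$, and hence in $\Delta(i)$, satisfies $p-q=\sigma_i-\sigma_j$.*

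*Proof.* Let $A=\bigoplus_{j,i}\mathrm{Hom}(P(j),P(i))$. Deligne's splitting [De, 1.2.11] is functorial and compatible with tensor products. So it makes $A$ a bigraded algebra, and it makes the modules corresponding to $\Delta(i)$ and $\nabla(i)$ bigraded. We use the grading by $p-q$. The duality $\vee$ preserves $p-q$, so Proposition 6.2 also holds for $\nabla(i)$.

Suppose that $L(j)$ and $L(l)$ have full support. By graded BGG reciprocity, $P(l)$ has a filtration with layers $\Delta(i)\otimes\mathrm{Hom}(P(l),\nabla(i))^*$. Proposition 6.2 then shows that $\mathrm{Hom}(P(j),P(l))$ is concentrated in degree $\sigma_{L(l)}-\sigma_{L(j)}$. After shifting the gradings of these projectives, $\mathrm{End}(P^\circ)$ is concentrated in degree $0$.

Now let $l\in I$ be arbitrary. By (G2), $\mathrm{Hom}(P^\circ,P(l))$ is an indecomposable $\mathrm{End}(P^\circ)$-module. Its graded components are submodules, so it is concentrated in a single degree $\sigma_l$. By (G2) again, $\mathrm{Hom}(P(j),P(i))$ acts faithfully from $\mathrm{Hom}(P^\circ,P(j))$ to $\mathrm{Hom}(P^\circ,P(i))$. So it is concentrated in degree $\sigma_i-\sigma_j$. ∎

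## 7. Proofs of the main results

*Proof of Theorem 1.1.* For $i,l,j\in I$, define Laurent polynomials in $\xi$ and $\eta$ as follows. Let $D_{il}$ be the sum of the monomials $\xi^p\eta^q$ over the types of $L(l)$ in $\Delta(i)$. Let $B_{lj}$ be the alternating sum of the corresponding polynomials for the cohomology pairs of $K^d(L(l))_j$.

Consider the spectral sequence of Lemma 4.2 for $K^d(\Delta(i))_j$. Its first differential is bigraded. It converges to a line of type $(0,0)$ if $j=i$, and to zero otherwise. Taking Euler characteristics gives $DB=1$.

By Theorem 6.3, $D_{il}$ is homogeneous of degree $\sigma_i-\sigma_l$ for the grading by $p-q$. The inverse matrix $B$ therefore has the same property. There is no cancellation in $B_{lj}$, because $\mathrm{Harm}_m$ has weight $-m$. By Corollary 3.2(b), this means that
$$2p+m=\sigma_l-\sigma_j\quad\text{whenever }\mathrm{Harm}_m(L(l))_j\text{ has a nonzero part of degree }p. \tag{7.1}$$

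Take $\kappa=-c_\chi$ and $L=L(\chi)$, and put
$$\ell=\sum_{n,p}[L_n^p]\,u^nv^{n-2p}.$$
For $j=(\psi,n)$, the coefficients of §1.2 are
$$b=\sum_{m,p}(-1)^m\dim K_m(L)_j^p\;v^{n-2p},\qquad b'=\sum_{m,p}(-1)^m\dim K_m(L)_j^p\;v^{n-2p-2m}.$$
These are the graded Euler characteristics of the complexes with differentials $d_0$ and $d_1^*$. So Corollary 3.2(a) gives (R1) and (R2).

If $E(j)=0$, we may replace $K_m$ by $\mathrm{Harm}_m$. Then (7.1) gives (R3), with
$$\pi_{\chi\psi}(v)=\sum_m(-v)^m\dim\mathrm{Harm}_m(L)_j .$$
The term $m=0$ vanishes for $n>0$. Since $\mathrm{Harm}_m(L)_j$ is dual to $\mathrm{Ext}^m(L,\nabla(j))$, we obtain (a) and (b).

Setting $\xi=\eta=v^{-1}$ in $DB=1$ gives (c), because the weight filtration of $\Delta(i)$ is its radical filtration.

For (d), grade the algebra $A$ by $-(p+q)$. This grading is nonnegative, and its degree zero part is semisimple. So $\mathrm{Ext}^m(L(l),\nabla(j))$ lives in internal degrees at least $m$. The graded Euler characteristics of these groups form the inverse of the graded decomposition matrix. By (b) and (c), they are therefore equal to $\sum_m(-v)^m\dim\mathrm{Ext}^m(L(l),\nabla(j))$.

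Comparing the coefficients of $v^m$ by induction on $m$ shows that $\mathrm{Ext}^m$ lives in internal degree exactly $m$. The same argument applies to $\mathrm{Ext}^m(\Delta(j),L(l))$, by the duality $\vee$. So $A$ is standard Koszul, and it is Koszul by [ADL]. ∎

*Proof of Theorem 1.2.* We use the notation of §5. Let $\Pi$ be the intersection of all the complex hyperplanes $E_j=0$ which contain both $(1,k)$ and $(1,k')$. It is defined over $\mathbb R$. Choose a real point $(1,k'')\in\Pi$ at which the only vanishing $E_j$ are those that vanish on all of $\Pi$. Let $X^+\subset X^-$ be the modules attached to this point.

For each label, this inclusion is given by a matrix of homogeneous polynomials. By Lemma 5.2, on the line through $(1,k'')$ it is the Rees map of a morphism of mixed modules, and such a morphism is strict. So its rank at $(1,k'')$ equals its rank at the origin.

The same holds at all nearby real points of $\Pi$, and these are Zariski dense in $\Pi$. Thus the generic rank on $\Pi$ equals the rank at the origin. By homogeneity and semicontinuity, the rank is constant on $\Pi$.

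It remains to identify the inclusion at $(1,k)$. Let $j=(\psi,n)$ be a label of positive degree such that $E_j$ does not vanish on $\Pi$. By hypothesis, either $E_j(1,k)\ne0$, or $\psi$ is not in the block of $\chi$ for $k$. In both cases, $K^d(-)_j$ and $K^\partial(-)_j$ are acyclic for $\Delta_k(\chi)$ and for $\nabla_k(\chi)$.

By Lemma 2.3, the inclusion therefore specializes to the canonical map $\Delta_k(\chi)\to\nabla_k(\chi)$, whose image is $L_k(\chi)$. The same holds for $k'$, and the theorem follows. ∎

*Proof of Corollary 1.3.* By [GGOR, §5] and [Et], the exact functor $\mathrm{KZ}$ identifies the category of finite-dimensional $\mathcal H_k$-modules with the quotient of category $\mathcal O$ by the torsion modules. It satisfies $\dim\mathrm{KZ}(M)=\dim_{\mathbb C(\mathfrak h)}\Phi M$, and it induces a bijection on blocks. It sends the $\Delta(\chi)$ to specializations of the simple modules of the generic Hecke algebra. So (a) follows from Theorems 1.1 and 1.2.

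For (b), choose a parameter $k$ over the given point, and an irreducible analytic branch $Z'$ through $k$ of the preimage of $Z$. Let $k'\in Z'$ be very general. Then every difference $c_\chi-c_\psi$ which is an integer at $k'$ is constant on $Z'$.

The blocks are the classes of the equivalence relation generated by the non-vanishing of $\mathrm{Ext}^*(\Delta(\psi),\Delta(\chi))$. These groups are computed by the finite complexes $K^\partial(\Delta(\chi))_j$, so their non-vanishing is a closed condition. Hence the block partition of $\mathrm{Irr}\,W$ at $k'$ refines the one at $k$.

If the numbers of blocks agree, then so do the partitions. Theorem 1.2 now applies to $k$ and $k'$ for every $\chi$, and (b) follows from (a). ∎

## References

[ADL] I. Ágoston, V. Dlab, E. Lukács, *Quasi-hereditary extension algebras*, Algebr. Represent. Theory 6 (2003).

[ALTV] J. Adams, M. van Leeuwen, P. Trapa, D. Vogan, *Unitary representations of real reductive groups*, Astérisque 417 (2020).

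[Ar] S. Ariki, *On the decomposition numbers of the Hecke algebra of $G(m,1,n)$*, J. Math. Kyoto Univ. 36 (1996).

[BGS] A. Beilinson, V. Ginzburg, W. Soergel, *Koszul duality patterns in representation theory*, J. Amer. Math. Soc. 9 (1996).

[BP] M. Balagović, A. Puranik, *Irreducible representations of the rational Cherednik algebra associated to the Coxeter group $H_3$*, J. Algebra 405 (2014).

[Ch] T. Chmutova, *Representations of the rational Cherednik algebras of dihedral type*, J. Algebra 297 (2006).

[CM] M. Chlouveraki, H. Miyachi, *Decomposition matrices for $d$-Harish-Chandra series: the exceptional rank two cases*, LMS J. Comput. Math. 14 (2011).

[De] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).

[DO] C. Dunkl, E. Opdam, *Dunkl operators for complex reflection groups*, Proc. London Math. Soc. 86 (2003).

[DV] D. Davis, K. Vilonen, *Mixed Hodge modules and real groups*, arXiv:2202.08797.

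[Et] P. Etingof, *Proof of the Broué–Malle–Rouquier conjecture in characteristic zero (after I. Losev and I. Marin–G. Pfeiffer)*, Arnold Math. J. 3 (2017).

[EW] B. Elias, G. Williamson, *The Hodge theory of Soergel bimodules*, Ann. of Math. 180 (2014).

[GGOR] V. Ginzburg, N. Guay, E. Opdam, R. Rouquier, *On the category $\mathcal O$ for rational Cherednik algebras*, Invent. Math. 154 (2003).

[GJ] M. Geck, N. Jacon, *Representations of Hecke algebras at roots of unity*, Springer, 2011.

[GN] E. Gorsky, A. Neguț, *Infinitesimal change of stable basis*, Selecta Math. 23 (2017).

[HW] J.-S. Huang, K. D. Wong, *A Casselman–Osborne theorem for rational Cherednik algebras*, Transform. Groups 23 (2018).

[Lo] I. Losev, *Proof of Varagnolo–Vasserot conjecture on cyclotomic categories $\mathcal O$*, Selecta Math. 22 (2016).

[LT] B. Leclerc, J.-Y. Thibon, *Canonical bases of $q$-deformed Fock spaces*, Int. Math. Res. Not. (1996).

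[Ro] R. Rouquier, *$q$-Schur algebras and complex reflection groups*, Mosc. Math. J. 8 (2008).

[RSVV] R. Rouquier, P. Shan, M. Varagnolo, E. Vasserot, *Categorifications and cyclotomic rational double affine Hecke algebras*, Invent. Math. 204 (2016).

[SV] W. Schmid, K. Vilonen, *Hodge theory and unitary representations of reductive Lie groups*, in Frontiers of Mathematical Sciences, International Press, 2011.

[Th] U. Thiel, *Blocks in flat families of finite-dimensional algebras*, Pacific J. Math. 295 (2018).

[Va] E. Vasserot, *Induced and simple modules of double affine Hecke algebras*, Duke Math. J. 126 (2005).

[We] B. Webster, *Rouquier's conjecture and diagrammatic algebra*, Forum Math. Sigma 5 (2017).
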